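\documentclass[12pt]{article}
\usepackage{amssymb,amsmath,amsthm}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{question}[theorem]{Question}
\newtheorem{letterthm}{Theorem}
\renewcommand{\theletterthm}{\Alph{letterthm}}
\newtheorem{lettercor}[letterthm]{Corollary}

\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\F}{\mathbb{F}}
\newcommand{\Alt}{\mathrm{Alt}}
\newcommand{\Sym}{\mathrm{Sym}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\pe}{\mathrel{+}=}
\newcommand{\one}{\mathbf{1}}

\title{Alternating quotients of Kazhdan groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
We construct a finitely presented group with Kazhdan's property~(T) that maps onto the alternating group $A_n$ for every $n$. Kazhdan groups with infinitely many alternating quotients were already known, but the degrees obtained were of a very special form. The same construction gives every symmetric group, and the Kazhdan group can be taken to be torsion-free and hyperbolic. The proof is an algebraic counterpart of Wilton's construction of alternating quotients of free groups.
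\end{abstract}

\begin{definition}
A discrete group $G$ has \emph{property (T)}, or is a \emph{Kazhdan group}, if there are a finite subset $S\subseteq G$ and $\kappa>0$ such that, in any unitary representation of $G$ without non-zero invariant vectors, every unit vector is moved a distance at least $\kappa$ by some element of $S$.
\end{definition}

Alternating quotients are plentiful when the finite actions of a group can be cut and pasted. Everitt proved Higman's conjecture that every finitely generated non-elementary Fuchsian group maps onto all but finitely many alternating groups \cite{everitt}. Wilton separated subgroups of free groups in alternating quotients \cite{wilton}, and Buran extended this to surface groups and to many right-angled Coxeter groups \cite{buran}.

Kazhdan groups lie at the other extreme. Their finite Schreier graphs are expanders, so they cannot be assembled from large pieces joined along a few edges. It is therefore of interest to know which families of finite groups can be quotients of a single Kazhdan group. We use the terminology of Ershov, Jaikin-Zapirain and Kassabov \cite{ejk}.

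\begin{definition}
A \emph{mother group} for a family of finite groups is a group that maps onto every member of the family.
\end{definition}

The finite simple groups of Lie type and rank at least two have a Kazhdan mother group \cite{ejk}. That theorem does not cover the alternating groups. Kassabov proved that they have Cayley graphs forming a family of expanders \cite{kassabov}, but his proof does not provide a Kazhdan mother group.

Some infinite subfamilies are known to have one. The group $\mathrm{Aut}(F_5)$ has infinitely many alternating quotients by a theorem of Gilman \cite{gilman}, and it has property~(T) by a theorem of Kaluba, Nowak and Ozawa \cite{kno}. Following the work of Caprace, Conder, Kaluba and Witzel on simple quotients of large rank \cite{cckw}, Caprace and Kassabov found Kazhdan groups of polynomial automorphisms with infinitely many alternating quotients, and explicit hyperbolic examples \cite{ck}. Bartholdi and Kassabov obtained large direct powers of alternating groups \cite{bk}. In these constructions the degrees come from point counts over finite fields, such as $p^k-1$. As far as we are aware, it has remained open whether the whole family of alternating groups has a Kazhdan mother group. We show that it does.

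\begin{letterthm}\label{t: Alternating}
There is a finitely presented group with property (T) that maps onto the alternating group $A_n$ for every $n$.
\end{letterthm}

One further involution takes care of the symmetric groups.

\begin{letterthm}\label{t: Symmetric}
There is a finitely presented group with property (T) that maps onto the symmetric group $S_n$ for every $n$.
\end{letterthm}

Together with \cite{ejk} and a version of the Rips construction, these theorems have the following consequence.

\begin{lettercor}\label{c: Hyperbolic}
There is a torsion-free hyperbolic group with property (T) that maps onto every finite alternating group, every finite symmetric group, every sporadic simple group, and every finite simple group of Lie type and rank at least two.
\end{lettercor}

\begin{remark}
Up to a finite direct factor, the group in Theorem \ref{t: Alternating} is one of the groups $G_r$ presented in Definition \ref{d: G_r}. The value of $r$ that our proof gives is enormous, and we have not tried to reduce it.
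\end{remark}

\begin{remark}
Theorems \ref{t: Alternating} and \ref{t: Symmetric} imply Kassabov's theorem that the groups $A_n$ and $S_n$ are expanders with respect to generating sets of bounded size. We do not use that theorem, or the character estimates on which it rests.
\end{remark}

The plan of the proof is taken from \cite{wilton}. Wilton starts with a partial action and attaches a long path, whose length he chooses in order to control the degree. He arranges that some element has small support, applies a theorem of Jordan to see that the image is alternating or symmetric, and decides between the two by means of a small additional piece.

A Kazhdan group has no Schreier graphs containing such long paths. We therefore use a \emph{tail} of coordinates in a vector space over a finite field, in which each coordinate can disturb its predecessor. The tail carries labels, and these can be chosen so that exactly a prescribed number of points are unable to reach a fixed large set, the \emph{core}. The action on the core supplies 3-cycles, and Jordan's theorem shows that the action on the orbit of the core is alternating. The key result is Lemma \ref{l: Alternating tail}.

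Property (T) survives because all the generators are polynomial maps of bounded degree. This source of Kazhdan groups is due to Caprace and Kassabov \cite{ck} and was developed by Bartholdi and Kassabov \cite{bk}. It rests on the criterion of Dymara and Januszkiewicz \cite{dj}, as refined by Ershov and Jaikin-Zapirain \cite{ej}. What is new here is the exact control of the size of the orbit.

Our group is designed for its purpose, and the method says nothing about the best-known example.

\begin{question}
Does $\mathrm{Aut}(F_5)$ map onto all but finitely many alternating groups?
\end{question}

Section \ref{s: Shears} defines the groups $G_r$ and explains how polynomial maps give actions of them. Section \ref{s: T} gives a short proof that they have property~(T). Section \ref{s: Alternating} contains the construction and the proofs of the results stated above.

\section{Permutations and shears}\label{s: Shears}

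Throughout, $p=67$ and $q=p^5$. The subscripts $i$ and $j$ range over $\mathbb{Z}/5$. Permutations act on the left, and $[g,h]=ghg^{-1}h^{-1}$.

\begin{definition}\label{d: G_r}
For $r\geq 1$, let $E_0,\ldots,E_4$ be copies of the additive group $\F_p^r$. The group $G_r$ is the quotient of $E_0*\cdots*E_4$ by the relations
\begin{equation}\label{e: relations}
[efe^{-1},f']=1,\qquad [e,[e,[e,[e,[e,f]]]]]=1,
\end{equation}
imposed for all $e\in E_i$ and $f,f'\in E_j$ whenever $j-i\in\{1,2\}$.
\end{definition}

The group $G_r$ is finitely presented. Note that any two distinct elements of $\mathbb{Z}/5$ can be named $i$ and $j$ so that $j-i\in\{1,2\}$.

Let $J$ be a finite set and let $X=(\F_p^5)^J$. A point $x\in X$ has a \emph{register} $x^\alpha=(x^\alpha_0,\ldots,x^\alpha_4)\in\F_p^5$ for each $\alpha\in J$. We write $x_i=(x_i^\alpha)_{\alpha\in J}\in\F_p^J$, and we write $\one$ for the value $(1,1,1,1,1)$ of a register.

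\begin{definition}
An \emph{$i$-shear} is a permutation of $X$ that replaces $x_i$ by $x_i+\phi(x_{i-1},x_{i-2})$ and leaves $x_j$ unchanged for $j\neq i$. Here $\phi:\F_p^J\times\F_p^J\to\F_p^J$ is a polynomial map of degree at most four.
\end{definition}

We specify a shear by listing the coordinates that change, using the notation $x^\alpha_i\pe\psi$ for the addition of $\psi$ to $x^\alpha_i$. Composing two $i$-shears adds their polynomial maps, so the $i$-shears form an elementary abelian $p$-group.

\begin{lemma}\label{l: Actions}
Any homomorphisms from $E_i$ to the group of $i$-shears, one for each $i$, extend to an action of $G_r$ on $X$. In particular, a group generated by at most $r$ $i$-shears for each $i$ is a quotient of $G_r$.
\end{lemma}
\begin{proof}
Let $j-i\in\{1,2\}$. Let $e$ be an $i$-shear and let $f$ be a $j$-shear, which adds $\phi(x)$ to $x_j$. The permutations that add to $x_j$ a function of the other four vectors form an abelian group. Since $j\notin\{i,i-1,i-2\}$, the shear $e$ neither changes $x_j$ nor depends on it. So $e$ normalises this abelian group, which gives the first relation in \eqref{e: relations}.

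The conjugate $e^tfe^{-t}$ adds $\phi(e^{-t}x)$ to $x_j$. For fixed $x$, the point $e^{-t}x$ is an affine function of $t$, so $\phi(e^{-t}x)$ is a polynomial of degree at most four in $t$. The iterated commutator in \eqref{e: relations} adds to $x_j$ the fifth difference of this polynomial, which is zero.
\end{proof}

The point of Lemma \ref{l: Actions} is that $J$ is unrestricted. A single shear may change arbitrarily many registers.

\section{Property (T)}\label{s: T}

The results of this section follow \cite{dj,ej,ck}. We include proofs because the case that we need is brief.

In a unitary representation of $G_r$, or of a subgroup containing the image of $E_i$, let $P_i$ be the orthogonal projection onto the vectors fixed by $E_i$. Put
\[
\epsilon=\sqrt{4/(p-1)}<1/4.
\]

\begin{lemma}\label{l: Angle}
If $i\neq j$, then the subgroup $H$ of $G_r$ generated by $E_i$ and $E_j$ is finite, and $\|P_jP_i\|\leq\epsilon$ in every non-trivial irreducible unitary representation of $H$.
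\end{lemma}
\begin{proof}
We may assume that $j-i\in\{1,2\}$. Let $N$ be the subgroup generated by the $E_i$-conjugates of $E_j$. By the first relation in \eqref{e: relations}, $N$ is a finite elementary abelian $p$-group. It is normal in $H$, and $H=NE_i$ is finite. Write $N$ additively, as a module over $E_i$. The second relation says that $(e-1)^5f=0$ for $e\in E_i$ and $f\in E_j$.

Consider a non-trivial irreducible representation of $H$. If $N$ acts trivially, then any vector fixed by $E_i$ is fixed by $H$, so $P_i=0$. Otherwise, by Clifford's theorem, the characters of $N$ that occur form a single $E_i$-orbit of non-trivial characters. Write one of them as $\omega^\ell$, where $\omega$ is a primitive $p$th root of unity and $\ell:N\to\F_p$ is linear.

Choose $e_0\in E_i$ and $f\in E_j$ with $\ell(e_0f)\neq0$. For each $e\in E_i$, the function
\[
t\mapsto\ell(e_0e^tf)=\sum_{m=0}^4\binom{t}{m}\,\ell\bigl(e_0(e-1)^mf\bigr)
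\]
is a non-zero polynomial of degree at most four on $\F_p$. The affine lines through $e_0$ partition $E_i\smallsetminus\{e_0\}$ into sets of size $p-1$, and each of these contains at most four elements $e'$ with $\ell(e'f)=0$. Hence the proportion of characters in the orbit that are trivial on $E_j$ is at most $\epsilon^2$.

If $\xi$ is fixed by $E_i$, then its components in the character spaces of $N$ all have the same norm. The projection $P_j$ retains just those components whose character is trivial on $E_j$. Therefore $\|P_j\xi\|\leq\epsilon\|\xi\|$.
\end{proof}

\begin{theorem}\label{t: T}
For every $r$, the group $G_r$ has property (T).
\end{theorem}
\begin{proof}
Put $Q_i=1-P_i$, and let $i\neq j$. In a non-trivial irreducible representation of $\langle E_i,E_j\rangle$, Lemma \ref{l: Angle} gives
\[
\|\xi+\xi'\|^2\leq(1+\epsilon)(\|\xi\|^2+\|\xi'\|^2)
\]
for $\xi$ in the image of $P_i$ and $\xi'$ in the image of $P_j$. Hence $\|P_i+P_j\|\leq1+\epsilon$, and so $Q_i+Q_j\geq1-\epsilon$. In the trivial representation, $Q_i+Q_j=0$. Since $\langle E_i,E_j\rangle$ is finite, it follows that
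\[
(Q_i+Q_j)^2\geq(1-\epsilon)(Q_i+Q_j)
\]
in every unitary representation of $G_r$.

Let $\Delta=\sum_iQ_i$. Summing over the ten unordered pairs, we obtain
\[
\Delta^2=\sum_{\{i,j\}}(Q_i+Q_j)^2-3\Delta\geq(1-4\epsilon)\Delta.
\]
The kernel of $\Delta$ is the space of invariant vectors. If it is zero, then $\Delta\geq1-4\epsilon>0$. In that case every unit vector $\xi$ satisfies $\|\xi-P_i\xi\|^2\geq(1-4\epsilon)/5$ for some $i$. As $P_i\xi$ is the average of the $E_i$-translates of $\xi$, some element of $E_i$ moves $\xi$ a distance at least $\sqrt{(1-4\epsilon)/5}$.
\end{proof}

\section{Alternating quotients}\label{s: Alternating}

We now construct an alternating action of every large degree from a bounded number of shears. We use Jordan's theorem in the following form \cite[Theorem 3.3A]{dm}.

\begin{theorem}[Jordan]\label{t: Jordan}
A primitive permutation group on a finite set $\Omega$ that contains a 3-cycle contains $\Alt(\Omega)$.
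\end{theorem}

\begin{remark}\label{r: 3-cycles}
A permutation that moves a block of size at least two to another block moves at least four points. So a transitive group generated by 3-cycles is primitive, and is therefore the alternating group.
\end{remark}

We also need a standard fact about direct powers, which goes back to P.~Hall \cite{hall}.

\begin{lemma}\label{l: Hall}
Let $S$ be a non-abelian finite simple group, let $Y$ be a finite set, and let $\Lambda\leq S^Y$ contain the diagonal subgroup. Suppose that, for any distinct $y,y'\in Y$, some element of $\Lambda$ is trivial at $y$ and non-trivial at $y'$. Then $\Lambda=S^Y$.
\end{lemma}
\begin{proof}
Fix $y'$. For $y\neq y'$, the elements that are trivial at $y$ form a normal subgroup $\Lambda_y$ of $\Lambda$. Its projection at $y'$ is a non-trivial normal subgroup of $S$, and so is $S$. If two normal subgroups of $\Lambda$ project onto $S$ at $y'$, then so does their commutator subgroup, and hence so does their intersection. Thus $\bigcap_{y\neq y'}\Lambda_y$ is the whole factor at $y'$.
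\end{proof}

Let $B=\F_p^5\smallsetminus\{0\}$. The construction starts from an action on a single register, of the kind studied in \cite{ck}.

\begin{lemma}\label{l: One register}
The ten shears $v_i\pe v_{i-1}$ and $v_i\pe v_{i-1}v_{i-2}$ of $\F_p^5$ generate $\Alt(B)$.
\end{lemma}
\begin{proof}
Let $\Gamma$ be the group that they generate. The generators fix $0$ and have odd order, so $\Gamma\leq\Alt(B)$. Commutators of the linear generators give all the elementary transvections, so $\Gamma$ contains $\SL_5(\F_p)$. Conjugating by signed permutation matrices, we see that $\Gamma$ contains $v_i\pe v_jv_{j'}$ for all distinct $i,j,j'$.

We claim that $\Gamma$ contains $v_0\pe m$ and $v_1\pe m$ for every non-constant monomial $m$ in $v_2,v_3,v_4$. This holds when $m$ has degree one. For $j\in\{2,3,4\}$, the commutator of $v_0\pe v_1v_j$ and $v_1\pe m$ is $v_0\pe\pm mv_j$, and the same holds with $0$ and $1$ interchanged. The claim follows by induction.

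The indicator function $\delta$ of $(1,0,0)\in\F_p^3$ is a polynomial without constant term. So $\Gamma$ contains the permutation $g$ given by $v_0\pe\delta(v_2,v_3,v_4)$, and also its conjugate $g'$ given by $v_3\pe\delta(v_2,v_0,v_1)$. The supports of $g$ and $g'$ meet only in the point $v=(0,0,1,0,0)$. Hence $[g,g']$ is a 3-cycle on $\{v,gv,g'v\}$, and these three vectors are linearly independent.

Conjugating by $\SL_5(\F_p)$ gives the 3-cycles on all linearly independent triples. They generate a transitive group on $B$, and Remark \ref{r: 3-cycles} applies.
\end{proof}

We can now describe the space on which the construction takes place. Put
\[
K=q^{2q+1},\qquad k=2q+2,
\]
so that $q^k=Kq$. Fix a set of $2q$ \emph{labels}
\[
C=C_1\sqcup C_2\sqcup\{c_+,c_-\},\qquad |C_1|=|C_2|=q-1.
\]
The labels in $C_1$ are called \emph{wide} and the others \emph{narrow}. Given integers $a\geq0$ and $s\geq2$, let $X$ have the following registers:
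\begin{itemize}
\item a single register $v$;
\item a \emph{selector} register $u^c$ for each $c\in C$;
\item \emph{ballast} registers $z^{\mu,\nu}$, for $1\leq\mu\leq a$ and $1\leq\nu\leq k$;
\item \emph{tail} registers $w^1,\ldots,w^s$.
\end{itemize}
The ballast will determine the approximate size of the orbit. The tail will determine its exact size, and the selectors allow the same tail to be read in $2q$ different ways.

Let $Y$ be the set of values of the registers other than $v$ for which each of the $a$ vectors $z^\mu=(z^{\mu,1},\ldots,z^{\mu,k})\in\F_p^{5k}$ is non-zero. Put $X^*=\F_p^5\times Y\subseteq X$. Then
\begin{equation}\label{e: size of X}
|X^*|=KMq^s,\qquad\text{where } M=(q^k-1)^a.
\end{equation}
The \emph{core} is the subset $B\times Y$ of $X^*$ on which $v\neq0$.

For each $i$, let $\Sigma_i$ consist of the following affine permutations of $Y$:
\begin{itemize}
\item $u^c_i\pe1$, for $c\in C$;
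\item $z^{\mu,\nu}_i\pe z^{\mu,\nu'}_{i-1}$, for all $\mu,\nu,\nu'$;
\item $w^s_i\pe1$;
\item the \emph{shift}, which performs $w^l_i\pe w^{l+1}_{i-1}$ for all $1\leq l<s$ at once.
\end{itemize}
The \emph{core shears} are the following $i$-shears, for each $i$:
\begin{enumerate}
\item[(C1)] $v_i\pe v_{i-1}$ and $v_i\pe v_{i-1}v_{i-2}$;
\item[(C2)] $v_i\pe v_{i-1}\zeta_{i-1}$, where $\zeta$ is a selector register, a ballast register or $w^1$;
\item[(C3)] $(v,y)\mapsto(v,\sigma^{v_{i-1}}y)$, for $\sigma\in\Sigma_i$.
\end{enumerate}
They have degree at most two, they preserve $X^*$, and they fix every point with $v=0$.

\begin{lemma}\label{l: Core}
The group $\Gamma_0$ of permutations of $X^*$ generated by the core shears contains $\Alt(B\times Y)$.
\end{lemma}
\begin{proof}
Let $L\leq\Sym(Y)$ be generated by the sets $\Sigma_i$. We first record two properties of $L$.

\emph{The group $L$ is transitive on $Y$.} Each generator affects only the selectors, or only one vector $z^\mu$, or only the tail, so these can be considered separately. On the selectors we have all translations. On $z^\mu$, commutators of the given transvections yield all the elementary transvections of $\F_p^{5k}$, and $\SL_{5k}(\F_p)$ is transitive on non-zero vectors. On the tail we have all translations of $w^s$. Conjugating the translation of $w^{l+1}_{i-1}$ by the shift in $\Sigma_i$ multiplies it by the translation of $w^l_i$. So we obtain all translations of the tail by downward induction on $l$.

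\emph{For distinct $y,y'\in Y$, there is $g\in L$ such that $gy$ and $gy'$ differ in one of the registers $\zeta$ listed in (C2).} If $y$ and $y'$ agree in all these registers, then the first tail register in which they differ is $w^l$ for some $l\geq2$. A suitable shift makes them differ in $w^{l-1}$, and we conclude by induction.

By Lemma \ref{l: One register}, $\Gamma_0$ contains $\Alt(B)$, acting on the first factor of $B\times Y$. Let $A\subseteq B$ have $p$ elements. We claim that, for each $g\in L$, there is $\tilde g\in\Gamma_0$ that preserves the coordinate $v$ and acts on $A\times Y$ as $(v,y)\mapsto(v,gy)$. It suffices to consider $g=\sigma\in\Sigma_i$. Some element of $\Alt(B)$ carries $A$ into the set $\{v_{i-1}=1\}$, which has $p^4$ elements. Conjugating the shear (C3) by this element proves the claim.

Next, regard $\Alt(B)^Y$ as a group of permutations of $B\times Y$ that preserve the second coordinate, and let $\Lambda=\Gamma_0\cap\Alt(B)^Y$. We check the hypothesis of Lemma \ref{l: Hall}. Given $y\neq y'$, choose $g\in L$, a register $\zeta$ as in (C2), and $i$ such that
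\[
\lambda:=\zeta_{i-1}(gy)\neq\zeta_{i-1}(gy').
\]
Let $\tau\in\Alt(B)$ be the transvection $v_i\pe v_{i-1}$. By (C1) and (C2), $\Lambda$ contains the element $\rho$ that acts over each point of $Y$ as $\tau^{\zeta_{i-1}-\lambda}$. Let $A$ be an orbit of $\tau$ of size $p$, and let $\pi\in\Alt(B)$ be a 3-cycle supported in $A$. No non-trivial power of $\tau$ preserves the support of $\pi$. Therefore $[\rho,\pi]$, which is supported in $A\times Y$, is trivial over $gy$ and non-trivial over $gy'$. It follows that $\tilde g^{-1}[\rho,\pi]\tilde g$ lies in $\Lambda$, is trivial over $y$, and is non-trivial over $y'$. By Lemma \ref{l: Hall}, $\Gamma_0$ contains $\Alt(B\times\{y\})$ for every $y\in Y$.

Finally, let $\Gamma_1$ be the normal subgroup of $\Gamma_0$ generated by its 3-cycles. Each set $B\times\{y\}$ lies in an orbit of $\Gamma_1$, and hence so does its image under the shear (C3) associated to $\sigma\in\Sigma_i$. This image meets both $B\times\{y\}$ and $B\times\{\sigma y\}$, because $v_{i-1}$ takes the values $0$ and $1$ on $B$. Since $L$ is transitive on $Y$, the group $\Gamma_1$ is transitive on $B\times Y$. By Remark \ref{r: 3-cycles}, $\Gamma_1=\Alt(B\times Y)$.
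\end{proof}

We now label the tail. For each $c\in C$, choose any subset $I_c\subseteq\{1,\ldots,s\}$. Let $T_c$ be the set of $w=(w^1,\ldots,w^s)$ such that either $w=0$, or the first non-zero register $w^l$ satisfies $w^l=\one$ and $l\in I_c$. Thus
\begin{equation}\label{e: size of T}
|T_c|=1+\sum_{l\in I_c}q^{s-l}.
\end{equation}
Say that a point of $X^*$ \emph{selects} $c$ if $u^c=\one$, all the other selector registers are zero and, when $c$ is narrow, every ballast register is equal to $\one$. Let $D_c$ be the set of points of $X^*$ that select $c$ and satisfy $v=0$ and $w\in T_c$. The sets $D_c$ are disjoint, and
\begin{equation}\label{e: size of D}
|D_c|=\begin{cases}M|T_c|&\text{if $c$ is wide,}\\ |T_c|&\text{if $c$ is narrow.}\end{cases}
\end{equation}
Put
\[
D=\bigsqcup_{c\in C}D_c,\qquad\Omega=X^*\smallsetminus D.
\]

\begin{lemma}\label{l: Alternating tail}
For each $a$ there is a number $r(a)$ with the following property. For all $s\geq2$ and all choices of the sets $I_c$, there is a collection of shears of $X$, containing at most $r(a)$ $i$-shears for each $i$, that preserve $\Omega$ and induce on it a generating set of $\Alt(\Omega)$.
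\end{lemma}
\begin{proof}
We add two families of shears to the core shears. They will be chosen so that:
\begin{enumerate}
\item the number of shears depends only on $a$;
\item every shear preserves $X^*$ and $D$;
\item every point of $\Omega$ can be moved into the core.
\end{enumerate}
Jordan's theorem will then finish the proof.

The first family detects points that select no label. For each $i$, take the shears $v_i\pe\phi$, where $\phi$ is one of the polynomials
\begin{gather*}
u^c_{i-1}-u^c_{i-2}\quad(c\in C),\qquad u^c_{i-1}u^{c'}_{i-1}\quad(c\neq c'),\qquad1-\sum_{c\in C}u^c_{i-1},\\
u^c_{i-1}\,(z^{\mu,\nu}_{i-1}-1)\quad(c\text{ narrow, all }\mu,\nu).
\end{gather*}
These polynomials vanish at a point of $X^*$, for all $i$, exactly when that point selects some label.

The second family reads the tail. For $c\in C$ and $1\leq l\leq s$, define the \emph{tests}
\[
\phi^1_{c,i,l}=w^l_{i-1}-w^l_{i-2},\qquad
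\phi^2_{c,i,l}=\begin{cases}w^l_{i-1}(w^l_{i-1}-1)&\text{if }l\in I_c,\\ w^l_{i-1}&\text{if }l\notin I_c.\end{cases}
\]
For fixed $c$ and $l$, all ten tests vanish exactly when either $w^l=0$, or $w^l=\one$ and $l\in I_c$. Write $w^0$ for $v$. For $c\in C$, $i\in\mathbb{Z}/5$ and $h\in\{1,2\}$, let $\gamma^h_{c,i}$ be the permutation that performs
\begin{equation}\label{e: tail shear}
w^{l-1}_i\pe u^c_{i-1}\,(1-w^{l-1}_{i-1})\,\phi^h_{c,i,l}
\end{equation}
for all $1\leq l\leq s$ at once. The right-hand sides have degree at most four and involve only coordinates with subscripts $i-1$ and $i-2$. So $\gamma^h_{c,i}$ is a single $i$-shear.

The number of core shears and of shears in these two families does not depend on $s$ or on the sets $I_c$. This proves 1.

The new shears do not change the selectors or the ballast, so they preserve $X^*$. The core shears and the first family fix $D$ pointwise, and $\gamma^h_{c,i}$ fixes $D_{c'}$ pointwise when $c'\neq c$. It remains to apply $\gamma^h_{c,i}$ to a point of $D_c$. If $w=0$, then all the tests vanish and the point is fixed. Otherwise, the first non-zero tail register is $w^l=\one$, with $l\in I_c$. The tests at positions $1,\ldots,l$ vanish, so $w^0,\ldots,w^{l-1}$ do not change. Nor does $w^l$: either $l=s$, or the quantity added to $w^l_i$ has the factor $1-w^l_{i-1}=0$. So the point stays in $D_c$. This proves 2.

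For 3, let $x\in\Omega$ have $v=0$. If $x$ selects no label, then a shear in the first family moves it into the core. So suppose that $x$ selects $c$. Since $x\notin D_c$, we have $w\notin T_c$. There is therefore a first non-zero tail register $w^l$, and some test $\phi^h_{c,i,l}$ is non-zero at $x$. Apply $\gamma^h_{c,i}$. The tests at earlier positions vanish, so the registers before $w^{l-1}$ remain zero, while $w^{l-1}$ becomes non-zero by \eqref{e: tail shear}. If $l=1$, we have reached the core. If $l>1$, the new point lies in $\Omega$ by 2, has $v=0$ and selects $c$, and its first non-zero tail register is $w^{l-1}$. Now 3 follows by induction on $l$.

Let $\Gamma\leq\Sym(\Omega)$ be generated by all our shears. By Lemma \ref{l: Core}, $\Gamma$ contains $\Alt(B\times Y)$, acting trivially outside the core. By 3, $\Gamma$ is transitive. The 3-cycles in $\Gamma$ generate a normal subgroup, whose orbits all have the same size. One of these orbits contains the core, which has $(1-1/q)|X^*|>|\Omega|/2$ points. So this normal subgroup is transitive, and it equals $\Alt(\Omega)$ by Remark \ref{r: 3-cycles}. Every shear has order dividing the odd prime $p$, and so is an even permutation of $\Omega$. Hence $\Gamma=\Alt(\Omega)$.
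\end{proof}

It remains to see that every large degree occurs with $a$ bounded. The labels $c_\pm$ are kept in reserve to control parity.

\begin{lemma}\label{l: Degrees}
There are $a_0$ and $n_0$ with the following property. For each $n\geq n_0$, there are $a<a_0$ and $s\geq2$ such that, for each $\eta\in\{0,1\}$, the sets $I_c$ can be chosen so that
\[
|\Omega|=n,\qquad I_{c_+}=I_{c_-},\qquad|D_{c_+}|=1+\eta.
\]
\end{lemma}
\begin{proof}
Let $I_{c_+}=I_{c_-}$ be empty if $\eta=0$ and equal to $\{s\}$ if $\eta=1$. Then $|D_{c_\pm}|=1+\eta$.

Any integer $0\leq t<q^s$ can be written as $\sum_{l=1}^sd_lq^{s-l}$ with $0\leq d_l\leq q-1$. Given $q-1$ labels, put $l$ in $I_c$ for exactly $d_l$ of them. By \eqref{e: size of T}, the sum of $|T_c|$ over these labels is $q-1+t$. Do this for $C_1$ with $t=t_1$, and for $C_2$ with $t=t_2$. By \eqref{e: size of X} and \eqref{e: size of D},
\[
|\Omega|=KMq^s-(M+1)(q-1)-2-2\eta-(Mt_1+t_2).
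\]
If $M\leq q^s$, then $Mt_1+t_2$ can be any integer in $[0,Mq^s)$. It therefore suffices to find $a$ and $s$ such that $M\leq q^s$ and
\begin{equation}\label{e: window}
2\leq R<Mq^s,\qquad\text{where }R=KMq^s-(M+1)(q-1)-2-n.
\end{equation}

Let $\theta=1-q^{-k}$, so that $M=\theta^aq^{ak}$ and $K\theta=K-1/q$. Choose $a_0$ with $\theta^{a_0}\leq1/q$, and put
\[
n_1=\bigl((q^k-1)^{a_0}+1\bigr)(q-1)+4.
\]
Given $n$, let $m$ be the integer with $Kq^{m-1}<n+n_1\leq Kq^m$, and let $a\geq0$ be the largest integer with $n+n_1\leq K\theta^aq^m$. Then $\theta^a>1/q$, so $a<a_0$. Put $s=m-ak$, so that $Mq^s=\theta^aq^m$. The choice of $a$ gives
\[
KMq^s-Mq^{s-1}<n+n_1\leq KMq^s.
\]
The right-hand inequality implies that $R\geq2$, and the left-hand one implies that $R<Mq^{s-1}+n_1$. As $n$ tends to infinity, so does $s$, while $M$ stays bounded. So for all large $n$ we have $s\geq2$, $M\leq q^s$ and $Mq^{s-1}+n_1\leq Mq^s$. This proves \eqref{e: window}.
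\end{proof}

From now on, let $r$ be the maximum of $r(a)$ over $0\leq a<a_0$.

\begin{proof}[Proof of Theorem \ref{t: Alternating}]
By Lemmas \ref{l: Actions}, \ref{l: Alternating tail} and \ref{l: Degrees}, the group $G_r$ maps onto $A_n$ for every $n\geq n_0$. It is finitely presented, and it has property (T) by Theorem \ref{t: T}. The group $G_r\times\prod_{n<n_0}A_n$ is as required.
\end{proof}

For symmetric quotients we adjoin an involution. Write each of the five groups $E_i$ in the definition of $G_{2r}$ as $\F_p^r\times\F_p^r$. Interchanging the two factors in every $E_i$ permutes the relations \eqref{e: relations}, and so defines an automorphism $\beta$ of $G_{2r}$ with $\beta^2=1$. Let $\widetilde G=G_{2r}\rtimes_\beta\mathbb{Z}/2$.

\begin{lemma}\label{l: Symmetric tail}
The group $\widetilde G$ maps onto $S_n$ for every $n\geq n_0$.
\end{lemma}
\begin{proof}
Take $a$, $s$ and the sets $I_c$ from Lemma \ref{l: Degrees}. Let $\iota$ be the involution of $X$ that interchanges the registers $u^{c_+}$ and $u^{c_-}$. It preserves $X^*$, interchanges $D_{c_+}$ and $D_{c_-}$, and fixes the rest of $D$ pointwise. So it preserves $\Omega$. Its number of 2-cycles on $X^*$ depends only on $a$ and $s$, and exactly $1+\eta$ of these lie in $D$. We may therefore choose $\eta$ so that $\iota$ is an odd permutation of $\Omega$.

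Map the first factor of each $E_i$ onto the group generated by the $i$-shears of Lemma \ref{l: Alternating tail}. Map the second factor by the $\iota$-conjugate of this homomorphism. The $\iota$-conjugate of an $i$-shear is an $i$-shear, so Lemma \ref{l: Actions} gives an action of $G_{2r}$ on $X$. It extends to $\widetilde G$, with the generator of $\mathbb{Z}/2$ acting as $\iota$. This action preserves $\Omega$, and its image in $\Sym(\Omega)$ contains both $\Alt(\Omega)$ and an odd permutation.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t: Symmetric}]
The group $\widetilde G\times\prod_{n<n_0}S_n$ contains $G_{2r}$ with finite index, so it is finitely presented and has property (T). By Lemma \ref{l: Symmetric tail}, it maps onto every $S_n$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{c: Hyperbolic}]
An extension of a Kazhdan group by a Kazhdan group is Kazhdan \cite[Section 1.7]{bhv}. By \cite{ejk}, some Kazhdan group maps onto every finite simple group of Lie type and rank at least two. Its direct product with the sporadic groups and the groups of Theorems \ref{t: Alternating} and \ref{t: Symmetric} is therefore a Kazhdan group with all the required quotients.

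We finish with an argument of Cornulier \cite{cornulier}. Every discrete Kazhdan group is a quotient of a finitely presented Kazhdan group \cite[Theorem 6.7]{shalom}. Every finitely presented group is the quotient of a torsion-free hyperbolic group by a normal subgroup with property (T) \cite[Theorem 1.1]{ow}. Applying these two results in turn gives a torsion-free hyperbolic group with the required quotients, and it is an extension of one Kazhdan group by another.
\end{proof}

\begin{thebibliography}{99}

\bibitem{bk}
Laurent Bartholdi and Martin Kassabov.
\newblock Property (T) and many quotients.
\newblock Preprint, 2023.

\bibitem{bhv}
Bachir Bekka, Pierre de~la Harpe and Alain Valette.
\newblock {\em Kazhdan's property (T)}.
\newblock Cambridge University Press, 2008.

\bibitem{buran}
Michal Buran.
\newblock Alternating quotients of right-angled Coxeter groups.
\newblock arXiv:1906.00857.

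\bibitem{cckw}
Pierre-Emmanuel Caprace, Marston Conder, Marek Kaluba and Stefan Witzel.
\newblock Hyperbolic generalized triangle groups, property (T) and finite simple quotients.
\newblock arXiv:2011.09276.

\bibitem{ck}
Pierre-Emmanuel Caprace and Martin Kassabov.
\newblock Tame automorphism groups with property (T) and alternating quotients.
\newblock {\em Transactions of the American Mathematical Society}, 376, 2023.

\bibitem{cornulier}
Yves de~Cornulier.
\newblock A note on quotients of word hyperbolic groups with Property (T).
\newblock Preprint, 2005.

\bibitem{dm}
John~D. Dixon and Brian Mortimer.
\newblock {\em Permutation groups}.
\newblock Graduate Texts in Mathematics 163, Springer, 1996.

\bibitem{dj}
Jan Dymara and Tadeusz Januszkiewicz.
\newblock Cohomology of buildings and their automorphism groups.
\newblock {\em Inventiones Mathematicae}, 150:579--627, 2002.

\bibitem{ej}
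Mikhail Ershov and Andrei Jaikin-Zapirain.
\newblock Property (T) for noncommutative universal lattices.
\newblock {\em Inventiones Mathematicae}, 179:303--347, 2010.

\bibitem{ejk}
Mikhail Ershov, Andrei Jaikin-Zapirain and Martin Kassabov.
\newblock Property (T) for groups graded by root systems.
\newblock {\em Memoirs of the American Mathematical Society}, 249(1186), 2017.

\bibitem{everitt}
Brent Everitt.
\newblock Alternating quotients of Fuchsian groups.
\newblock {\em Journal of Algebra}, 223:457--476, 2000.

\bibitem{gilman}
Robert Gilman.
\newblock Finite quotients of the automorphism group of a free group.
\newblock {\em Canadian Journal of Mathematics}, 29:541--551, 1977.

\bibitem{hall}
Philip Hall.
\newblock The Eulerian functions of a group.
\newblock {\em Quarterly Journal of Mathematics}, 7:134--151, 1936.

\bibitem{kno}
Marek Kaluba, Piotr~W. Nowak and Narutaka Ozawa.
\newblock $\mathrm{Aut}(\mathbb{F}_5)$ has property (T).
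\newblock {\em Mathematische Annalen}, 375:1169--1191, 2019.

\bibitem{kassabov}
Martin Kassabov.
\newblock Symmetric groups and expander graphs.
\newblock {\em Inventiones Mathematicae}, 170:327--354, 2007.

\bibitem{ow}
Yann Ollivier and Daniel~T. Wise.
\newblock Kazhdan groups with infinite outer automorphism group.
\newblock {\em Transactions of the American Mathematical Society}, 359:1959--1976, 2007.

\bibitem{shalom}
Yehuda Shalom.
\newblock Rigidity of commensurators and irreducible lattices.
\newblock {\em Inventiones Mathematicae}, 141:1--54, 2000.

\bibitem{wilton}
Henry Wilton.
\newblock Alternating quotients of free groups.
\newblock arXiv:1005.0015.

\end{thebibliography}

\end{document}
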